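\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ot}{\tilde O}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Approximating Rank-Width in Near-Linear Time and Testing Matroid Connectivity via Fast Rank-Cut Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rank of a cut in a graph is the rank over $\F_2$ of the adjacency matrix between its two sides. We look for a cut of rank at most $k$ that separates two given sets, or is balanced, or has a small side containing a given seed. For edge cuts, Forster et al.\ [SODA '20] solved the last problem by repeatedly reversing a path to a random vertex. We carry their method over to rank. Reversal is replaced by an algebraic shortcut of the path, which we perform in near-linear time although it may change every entry of the matrix. There are two applications. (The notation $\ot$ hides factors polylogarithmic in $n$.)
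\begin{enumerate}
\item A randomized algorithm that, in time $2^{O(k)}\ot(n+m)$, finds a rank-decomposition of width at most $4k$ or reports that the rank-width exceeds $k$. The earlier single-exponential algorithm takes time $O(8^kn^4)$ [Oum '08], and the earlier subcubic algorithms have bounds at least doubly exponential in $k$ [Fomin, Korhonen '22; Korhonen, Soko{\l}owski '24].
\item For every fixed $k\ge4$, a randomized $\ot(n^{\lfloor k/2\rfloor})$-time test for $k$-connectivity of a matroid given in standard form over a fixed finite field. The classical method solves $O(n^{k-1})$ matroid intersection problems. For binary matroids our exponent is optimal unless meet-in-the-middle can be beaten for $(k-1)$-XOR.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be a symmetric matrix with rows and columns indexed by $V$, such as the adjacency matrix of a graph over $\F_2$. The \emph{cut-rank} of $X\subseteq V$ is
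\[
\rho(X)=\rank A[X,V-X].
\]
It plays the role of cut size for dense graphs and for represented matroids. We study the problem of finding a set $X$ with $\rho(X)\le k$ under side constraints.

Our starting point is the local edge-cut algorithm of Forster, Nanongkai, Saranurak, Yang and Yingchareonthawornchai~\cite{FNSYY}. It searches from a seed. If the search does not get stuck, it reverses a path to a \emph{random} vertex. That vertex is likely to lie beyond the unknown cut, in which case the cut loses an edge. After about $k$ rounds the search must get stuck, and this exposes a cut. We give a version of this loop for cut-rank. For an $n\times n$ matrix with $m$ nonzero entries it finds
\begin{itemize}
\item a minimum-rank cut between two given sets, if its rank is at most $k$, in time $\poly(k)\,\ot(n+m)$ (Theorem~\ref{thm:min});
\item an approximately balanced cut of rank at most $k$ in time $2^{O(k)}\ot(n+m)$ (Theorem~\ref{thm:bal});
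\item a cut of rank at most $k$ around a seed, if one exists with at most $\nu$ vertices on the seed's side, in time $\poly(k)\,\ot(\nu^2)$ after preprocessing (Theorem~\ref{thm:local}).
\end{itemize}
For the first problem, Oum's algorithm~\cite{Oum} takes cubic time when $k$ is fixed.

\paragraph{Rank-Width.}
Oum and Seymour~\cite{OS} introduced rank-width in order to approximate clique-width. Many hard problems can be solved by dynamic programming once a decomposition of small width is known~\cite{CMR,BTV}, so the time to find the decomposition matters. For treewidth, constant-factor approximations with single-exponential dependence on the width and linear dependence on the size are known~\cite{BDD,Kor}. For rank-width these two goals have, to our knowledge, only been reached separately (Table~\ref{tab:rw}). We reach both at once, up to logarithmic factors.

\begin{theorem}[Main Result]\label{thm:main}
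There is a Monte Carlo algorithm that, given a graph with $n$ vertices and $m$ edges and an integer $k\ge1$, runs in time $2^{O(k)}(n+m)\polylog n$. With high probability it either outputs a rank-decomposition of width at most $4k$ or correctly reports that the rank-width exceeds $k$.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{cccc}
\textbf{Width found}&\textbf{Running time}&\textbf{Deterministic}&\textbf{Reference}\\
$3k+1$&$O(8^kn^9\log n)$&yes&\cite{OS}\\
$3k+1$&$O(8^kn^4)$&yes&\cite{Oum}\\
$3k-1$&$O_k(n^3)$&yes&\cite{Oum}\\
$k$&$O_k(n^3)$&yes&\cite{HO}\\
$2k$&$2^{2^{O(k)}}n^2$&yes&\cite{FK}\\
$k$&$O_k(n^{1+o(1)})+O(m)$&yes&\cite{KS}\\
$4k$&$2^{O(k)}\ot(n+m)$&no&\textbf{here}
\end{tabular}
\caption{Algorithms for graphs of rank-width at most $k$. The notation $O_k$ hides a function of $k$.}\label{tab:rw}
\end{table}

The running time is $(n+m)^{1+o(1)}$ for all $k=o(\log n)$. The algorithm of Korhonen and Soko{\l}owski~\cite{KS} remains better in other respects: it is exact and deterministic, and for constant $k$ it is faster on dense graphs by polylogarithmic factors.

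\paragraph{Matroid Connectivity.}
Testing whether an $n$-element matroid is $k$-connected reduces to $O(n^{k-1})$ matroid intersection problems; see the survey of Bixby and Cunningham~\cite{BC}. Specialized algorithms run in cubic time for $k=3$~\cite{BC79} and in time $O(n^{4.5}\sqrt{\log n})$ for $k=4$~\cite{Raj}. Our local algorithm roughly halves the exponent for every $k\ge4$.

\begin{theorem}\label{thm:matroid}
Fix $k\ge4$ and a finite field. There is a Monte Carlo algorithm that decides with high probability, in time $\ot(n^{\lfloor k/2\rfloor})$, whether the matroid represented by a given $n$-column matrix $[I\mid B]$ is $k$-connected.
\end{theorem}

An arbitrary representation can be put in this form in matrix multiplication time, which is within the bound when $k\ge6$. For binary matroids, a smaller exponent would break the meet-in-the-middle bound for finding at most $k-1$ vectors that sum to zero (Theorem~\ref{thm:lower}).

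\paragraph{Techniques and Their Sources.}
The random endpoint, and the sampling of seeds at doubling scales, are from~\cite{FNSYY}, which builds on the path reversal of Chechik et al.~\cite{CHILP}. Our augmenting paths are a form of Geelen's blocking sequences~\cite{Gee}, which Oum~\cite{Oum} used for cut-rank. Shortening such paths by pivots or local complementations is also classical~\cite{Tru,Bou}, but one pivot can cost $n^2$ operations and a path can need $n$ of them.

Our main observation is that, because $A$ is symmetric, the combined effect of all these pivots has rank $O(k)$ across every cut of the breadth-first order. It can therefore be computed and stored in near-linear size. For this we borrow two tools from numerical linear algebra: banded embeddings of semiseparable systems~\cite{CDG} and the peeling of hierarchical matrices~\cite{LLY}. The recursion for rank-width is that of~\cite{OS}, with size-balancing steps added as in Reed's treewidth algorithm~\cite{Reed}. Feige and Mahdian~\cite{FM} used random terminals to find balanced vertex separators.

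\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:global} develops the shortcut and finds minimum and balanced cuts, and Section~\ref{sec:local} gives the local algorithm. Sections~\ref{sec:rw} and~\ref{sec:matroid} contain the two applications.

\section{Preliminaries}\label{sec:prelim}

The input is a symmetric $V\times V$ matrix over a fixed finite field $\F_q$, given as a list of its $m$ nonzero entries. We put $n=|V|$ and assume $1\le k\le n$. Row $u$ of $A$ is written $A_u$. A \emph{cut} is a partition $(X,Y)$ of $V$, and its rank is $\rho(X)=\rho(Y)$. The function $\rho$ does not depend on the diagonal of $A$, and it changes by at most one when a vertex changes sides.

Let $\Lambda(A)=\{(z,zA):z\in\F^V\}$, where $\F$ is the field we compute in. Considering the left kernel of $A[X,V-X]$ gives
\begin{equation}\label{eq:lambda}
\rho(X)=|X|-\dim\{(z,w)\in\Lambda(A):\supp z\cup\supp w\subseteq X\}.
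\end{equation}

A \emph{rank-decomposition} is a tree of maximum degree three whose leaves are the elements of $V$. Each edge of the tree defines a cut, and the \emph{width} is the largest rank of these cuts. The \emph{rank-width} is the least possible width. We use two standard facts~\cite{OS}. Passing to a principal submatrix does not increase the rank-width. If the rank-width is at most $k$ and $W\subseteq V$ has at least two elements, then some cut of rank at most $k$ has at least $|W|/3$ elements of $W$ on each side.

\paragraph{Randomness.}
We take $\F$ to be an extension of $\F_q$, which does not change ranks. Each random choice of field elements below is bad only if a nonzero polynomial of degree $O(n)$ vanishes. By the Schwartz--Zippel lemma this has probability $O(n/|\F|)$. We let $|\F|$ be a sufficiently large polynomial in $n$ and the total number of operations. Then a field operation costs $\poly(k,\log n)$ time, and all these choices are good with high probability, meaning probability $1-n^{-c}$ for any desired constant $c$. We analyze the algorithms as if they always are good, and stop any run that exceeds its time bound. Output guarantees are understood to hold with high probability.

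We also need a standard linear sketch. Fix an order of $V$.

\begin{lemma}\label{lem:sketch}
Suppose we are given $N$ vectors in $\F^V$ with $s$ nonzero entries in total. With $\ot(n+N+s)$ operations overall, we can maintain a set $Y\subseteq V$ under deletions and support the following query in $\ot(L)$ operations: given a linear combination $y$ of $L$ of the vectors and a vertex $w_0$, return the first $w\ge w_0$ in $Y$ with $y(w)\ne0$, if there is one.
\end{lemma}
\begin{proof}
Draw $h(w)\in\F$ uniformly for each $w$. For each given vector $y_i$, keep a balanced tree on its support that returns $\sum_{w\in J\cap Y}h(w)y_i(w)$ for any interval $J$. Deleting $w$ updates only the trees with $y_i(w)\neq0$. By linearity we get the same sum for $y$. It is zero if $y$ vanishes on $J\cap Y$, and otherwise it is nonzero except with probability $1/|\F|$. Binary search now answers the query. Until the first wrong test, the tests are those that an exact structure would make. These are independent of $h$, so a union bound applies.
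\end{proof}

\section{Minimum and Balanced Rank Cuts}\label{sec:global}

This section proves the following two theorems.

\begin{theorem}\label{thm:min}
Given disjoint sets $X_0,Y_0\subseteq V$, we can in time $\poly(k)\,\ot(n+m)$ find a set $X$ minimizing $\rho(X)$ subject to $X_0\subseteq X\subseteq V-Y_0$, or report that the minimum exceeds $k$.
\end{theorem}

\begin{theorem}\label{thm:bal}
Let $n\ge100k$. In time $2^{O(k)}\ot(n+m)$ we can find a cut of rank at most $k$ whose sides have at least $n/20$ vertices each, or report that no cut of rank at most $k$ has at least $n/3$ vertices on each side.
\end{theorem}

\subsection{Witnesses and Shortcuts}\label{sec:shortcut}

A \emph{witness} of size $f$ is a pair of disjoint $f$-element sets $S,T\subseteq V$ with $A[S,T]$ nonsingular. We allow $f=0$, and always have $f\le k$ when we extend a witness. Put
\[
\alpha(u)=A[u,T]\,A[S,T]^{-1},\qquad \sigma(w)=A[S,w],\qquad D[u,w]=A[u,w]-\alpha(u)\cdot\sigma(w).
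\]
Here $\alpha(u)$ and $\sigma(w)$ lie in $\F^f$. The rows of $D$ in $S$ and its columns in $T$ are zero. The \emph{residual digraph} has vertex set $V-S-T$, and an arc $u\to w$ whenever $u\ne w$ and $D[u,w]\ne0$.

\begin{lemma}\label{lem:witness}
If $S\subseteq X\subseteq V-T$, then $\rho(X)\ge f$. Equality holds if and only if no arc of the residual digraph leaves $X-S$.
\end{lemma}
\begin{proof}
Let $Y=V-X$. The Schur complement of $A[S,T]$ in $A[X,Y]$ is $D[X-S,Y-T]$. Hence $\rho(X)=f+\rank D[X-S,Y-T]$.
\end{proof}

Fix a set of \emph{sources} in the residual digraph, and a shortest path $v_0,\dots,v_p$ with $p\ge1$ from the sources to a vertex $v_p$. Define the \emph{layer} $\ell(w)$ to be $0$ on $S$ and $p$ on $T$. Elsewhere let it be the minimum of $p$ and the distance of $w$ from the sources. Thus $\ell(v_j)=j$. If $\ell(w)\ge\ell(u)+2$, then $u\in S$, or $w\in T$, or $u\to w$ is not an arc. In each case $D[u,w]=0$. Since $A$ is symmetric,
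\begin{equation}\label{eq:far}
A[u,w]=A[w,u]=\alpha(u)\cdot\sigma(w)\qquad\text{whenever }\ell(w)\ge\ell(u)+2.
\end{equation}

Let $Q=\{v_1,\dots,v_{p-1}\}$. Choose a diagonal $Q\times Q$ matrix $\Theta$ with random nonzero diagonal entries, and let $K=\Theta-A[Q,Q]$. Its determinant is a nonzero polynomial in these entries, so we may assume that $K$ is nonsingular. To \emph{shortcut} the path is to replace $A$ by the symmetric matrix
\[
A'=A+\Delta,\qquad \Delta=A[V,Q]\,K^{-1}A[Q,V],
\]
and the witness by $(S+v_0,\,T+v_p)$. If $p=1$, then $\Delta=0$. This operation takes the place of path reversal.

\begin{lemma}\label{lem:shortcut}
The matrices $A$ and $A'$ have the same cut-rank function, and $(S+v_0,T+v_p)$ is a witness for $A'$.
\end{lemma}
\begin{proof}
Let $\Theta^+$ be $\Theta^{-1}$ padded with zeros to a $V\times V$ matrix. We have
\[
A'[Q,V]=(I+A[Q,Q]K^{-1})A[Q,V]=\Theta K^{-1}A[Q,V].
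\]
Thus $A\Theta^+A'=\Delta$, that is, $(I-A\Theta^+)A'=A$. The invertible map $(z,w)\mapsto(z-w\Theta^+,w)$ therefore sends $\Lambda(A)$ into $\Lambda(A')$, and onto it by dimension. It acts on each vertex separately, so it preserves $\supp z\cup\supp w$. The first claim follows from~\eqref{eq:lambda}.

For the second, pad $\Theta$ with zeros and consider the submatrix $Z$ of $A-\Theta$ with rows $(S+v_0)\cup Q$ and columns $(T+v_p)\cup Q$. The Schur complement of $A[S,T]$ in $Z$ is the submatrix of $D-\Theta$ with rows $v_0,\dots,v_{p-1}$ and columns $v_1,\dots,v_p$. Its $(v_i,v_j)$ entry is zero for $j>i+1$ and nonzero for $j=i+1$. So it is triangular and nonsingular, and hence $Z$ is nonsingular. The Schur complement of the block $-K$ in $Z$ is $A'[S+v_0,T+v_p]$, which is therefore nonsingular too.
\end{proof}

\subsection{Performing a Shortcut in Near-Linear Time}

We first show how to multiply by $\Delta$, and then how to recover a small representation of $\Delta$ from such products.

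\begin{lemma}\label{lem:mult}
Let $Q\subseteq U\subseteq V$. Given $\ell$ on $U$ and access to entries of $A$, we can multiply $A[U,Q]$ or $A[Q,U]$ by a vector, and solve a linear system with matrix $K$, using $\poly(k)\,|U|$ field operations and entry accesses.
\end{lemma}
\begin{proof}
For a vector $(z_j)$ indexed by $Q$, define
\[
g_i=\sum_{j\le i}z_j\alpha(v_j),\qquad h_i=\sum_{j\ge i}z_j\sigma(v_j).
\]
If $\ell(u)=i$, then~\eqref{eq:far} gives
\begin{equation}\label{eq:mult}
\sum_jA[u,v_j]z_j=g_{i-2}\cdot\sigma(u)+\alpha(u)\cdot h_{i+2}+\sum_{|j-i|\le1}A[u,v_j]z_j .
\end{equation}
This computes the product with $A[U,Q]$. The product with $A[Q,U]$ is computed in the same way, using prefix and suffix sums over the layers of $U$.

To solve $Kz=b$, treat the coordinates of the $g_i$ and $h_i$ as further unknowns, with equations $g_i=g_{i-1}+z_i\alpha(v_i)$ and $h_i=h_{i+1}+z_i\sigma(v_i)$. Write the equations of $Kz=b$ using~\eqref{eq:mult}. Ordered by $i$, this system has $(2f+1)|Q|$ unknowns and bandwidth $O(k)$, and it has a unique solution. Gaussian elimination with row pivoting solves it in $O(k^3|Q|)$ operations.
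\end{proof}

\begin{lemma}\label{lem:rank}
Order $V$ by nondecreasing layer. For every partition of this order into a prefix $U$ and a suffix $W$, we have $\rank\Delta[U,W]\le3f+4$.
\end{lemma}
\begin{proof}
Choose $i$ with $\ell\le i$ on $U$ and $\ell\ge i$ on $W$. Let $Q_1=\{v_j\in Q:j\le i\}$ and $Q_2=Q-Q_1$. By~\eqref{eq:far}, the matrices $A[U,Q_2]$ and $K[Q_1,Q_2]$ have rank at most $f$ once the column $v_{i+1}$ is removed. Likewise $A[Q_1,W]$ has rank at most $f$ once the rows $v_{i-1}$ and $v_i$ are removed.

Exchanging the two coordinates maps $\Lambda(K)$ to $\Lambda(K^{-1})$. So~\eqref{eq:lambda} gives $\rank K^{-1}[Q_1,Q_2]=\rank K[Q_1,Q_2]\le f+1$. Finally,
\begin{align*}
\Delta[U,W]={}&A[U,Q_2]\,K^{-1}[Q_2,Q]\,A[Q,W]+A[U,Q_1]\,K^{-1}[Q_1,Q_1]\,A[Q_1,W]\\
&+A[U,Q_1]\,K^{-1}[Q_1,Q_2]\,A[Q_2,W],
\end{align*}
and the three terms have rank at most $f+1$, $f+2$ and $f+1$.
\end{proof}

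A list of outer products $x_i^{\mathsf T}y_i$ has \emph{load} $L$ if every vertex lies in $\supp x_i\cup\supp y_i$ for at most $L$ indices $i$.

\begin{lemma}\label{lem:peel}
With $\poly(k)\,\ot(n)$ field operations and entry accesses, we can write the off-diagonal part of $\Delta$ as a sum of outer products with load $O(k\log n)$.
\end{lemma}
\begin{proof}
Let $d=3f+4$. Halve the order of Lemma~\ref{lem:rank} recursively. For an interval $J$ with halves $J'$ and $J''$, let $B_J=\Delta[J',J'']$. These blocks have rank at most $d$, and together with their transposes they partition the off-diagonal entries. It suffices to write each $B_J$ as a sum of $d$ outer products.

We process the $O(\log n)$ levels from the top. Subtracting the blocks of earlier levels from $\Delta$ leaves a matrix that is block diagonal with respect to the intervals of the current level. By Lemma~\ref{lem:mult} and the factorizations already found, we can multiply this matrix by a vector in $\poly(k)\,\ot(n)$ operations. One product with a vector supported on the right halves multiplies all current blocks $B_J$ by vectors of our choice. Vectors supported on the left halves do the same for the transposes. So $2d$ products yield $B_J\Omega_J$ and $\Omega'_JB_J$ for all current $J$, where $\Omega_J$ is random with $d$ columns and $\Omega'_J$ is random with $d$ rows.

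Drop the index $J$, and write $B=EF$ with inner dimension $\rank B$. Unless the random choice is bad, $\Omega'E$ has full column rank and $F\Omega$ has full row rank. Let $C=\Omega'B\Omega$, and compute a $d\times d$ matrix $C^-$ with $CC^-C=C$. Cancelling $\Omega'E$ and $F\Omega$ in this identity gives $(F\Omega)C^-(\Omega'E)=I$. Hence $B=(B\Omega)\,C^-\,(\Omega'B)$, which is the required factorization.
\end{proof}

\begin{lemma}\label{lem:round}
Over a sequence of at most $k+1$ shortcuts, each of the following takes time $\poly(k)\,\ot(n+m)$: a breadth-first search in the current residual digraph, computing its strong components in topological order, and performing the next shortcut.
\end{lemma}
\begin{proof}
We store the current matrix as the input plus a sum of outer products. A shortcut appends the products from Lemma~\ref{lem:peel}. Omitting the diagonal of $\Delta$ affects neither the cut-rank function nor the new witness. The load stays $O(k^2\log n)$, so an entry can be read in time $\poly(k,\log n)$.

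The matrix $D$ has the same form, with $f$ further outer products. Each row of $D$ is thus a known combination of $O(k^2\log n)$ vectors from a family with $O(m+k^2n\log n)$ nonzero entries in total. The family consists of the input rows and the right factors of the outer products. Apply Lemma~\ref{lem:sketch} with $Y$ the set of unvisited vertices of the residual digraph. A query then returns an unvisited out-neighbor of a given vertex, if there is one. Breadth-first and depth-first search need $O(n)$ such queries. The same holds for $D^{\mathsf T}$, so Kosaraju's two depth-first searches give the strong components in topological order.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:min} and~\ref{thm:bal}}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
Start with the empty witness, and maintain $S\subseteq X_0$ and $T\subseteq Y_0$. Search the residual digraph from the sources $X_0-S$. If the search reaches $Y_0-T$, shortcut a shortest path to that set. Otherwise let $X$ consist of $S$ and the vertices reached. By Lemma~\ref{lem:witness}, $\rho(X)=f$ and every feasible set has cut-rank at least $f$, so we return $X$. If $f$ reaches $k+1$, the minimum exceeds $k$. Lemma~\ref{lem:shortcut} shows that $\rho$ never changes, and Lemma~\ref{lem:round} gives the time.
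\end{proof}

For balanced cuts there are no given terminals, and we choose the ends of each path at random.

\paragraph{Algorithm.}
Start with the empty witness. For $f=0,1,\dots,k$:
\begin{enumerate}
\item Compute the strong components of the residual digraph, ordered so that no arc leaves any prefix of the order.
\item If every component has at most $5n/6$ vertices, take the shortest prefix whose union $Z$ has at least $n/20$ vertices, and return $S\cup Z$.
\item Otherwise draw $x$ and $y$ independently and uniformly from the largest component. If $x=y$ or $f=k$, return $\bot$. Otherwise shortcut a shortest path from $x$ to $y$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:bal}]
The prefix in step~2 exists, since $|S\cup T|\le2k\le n/50$. The returned set has cut-rank $f\le k$ by Lemma~\ref{lem:witness}. Its size is at least $n/20$ and at most $n/20+5n/6+n/100<19n/20$.

Now let $(X,Y)$ be a cut of rank at most $k$ with $|X|,|Y|\ge n/3$. Suppose that we reach step~3 with $S\subseteq X$ and $T\subseteq Y$. The largest component misses fewer than $n/6$ vertices, so it has at least $n/6$ vertices in each of $X$ and $Y$. Some arc then leads from $X$ to $Y$, and Lemma~\ref{lem:witness} gives $f<\rho(X)\le k$. With probability at least $1/36$ we draw $x\in X$ and $y\in Y$, and then $S\subseteq X$ and $T\subseteq Y$ still hold in the next round.

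So one run returns a cut with probability at least $36^{-k}$. We make $O(36^k\log n)$ independent runs, each in time $\poly(k)\,\ot(n+m)$ by Lemma~\ref{lem:round}.
\end{proof}

\section{Local Rank Cuts}\label{sec:local}

We next find a small side of a cut without reading the whole matrix. This section is needed only for matroid connectivity.

\begin{theorem}\label{thm:local}
After $\ot(n+m)$ preprocessing, the following query can be answered in time $\poly(k)\,\ot(\nu^2)$. The query consists of $k$, $\nu$ and disjoint sets $X_0,Y_0$ of size at most $\nu$.
\begin{itemize}
\item The answer is $\bot$ or a set $Z$ with $X_0\subseteq Z\subseteq V-Y_0$, $\rho(Z)\le k$ and $|Z|\le5k\nu$.
\item If some set $X$ satisfies $X_0\subseteq X\subseteq V-Y_0$, $\rho(X)\le k$ and $|X|\le\nu$, then the answer is a set with probability at least $2/3$.
\end{itemize}
\end{theorem}

\paragraph{Algorithm.}
Start with the empty witness. For $f=0,1,\dots,k$:
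\begin{enumerate}
\item Run breadth-first search in the residual digraph from the sources $X_0-S$. Interrupt it when it discovers a vertex of $Y_0$, and call that vertex $y$. Also interrupt it when $4k\nu$ vertices have been discovered, and in that case let $y$ be a uniformly random one of them.
\item If the search was not interrupted, return $S$ together with the discovered vertices.
\item If $f=k$ or $y\in X_0$, return $\bot$. Otherwise shortcut the path to $y$ in the search tree.
\end{enumerate}

\begin{lemma}
The algorithm has the two properties in Theorem~\ref{thm:local}.
\end{lemma}
\begin{proof}
We always have $S\subseteq X_0$ and $T\cap X_0=\emptyset$. A returned set contains $X_0$, avoids $Y_0$, and has at most $4k\nu+k$ vertices. Its cut-rank is $f$ by Lemma~\ref{lem:witness}.

Let $X$ be as in the second property. In each round, $y\in X$ has probability at most $\nu/(4k\nu)$. So with probability at least $3/4$, none of the first $k$ rounds picks $y\in X$. If the round $f=k$ is then reached, we have $S\subseteq X\subseteq V-T$ and $\rho(X)\le f$. By Lemma~\ref{lem:witness} the search stays inside $X$ and is not interrupted. Bad choices of field elements lower the probability by less than $1/12$.
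\end{proof}

\begin{lemma}
The algorithm can be implemented in time $\poly(k)\,\ot(\nu^2)$.
\end{lemma}
\begin{proof}
Let $A^0$ be the input matrix. The preprocessing applies Lemma~\ref{lem:sketch} to its rows, with $Y=V$ and no deletions. Let $U$ consist of $X_0$ and all vertices discovered so far, so that $|U|=O(k^2\nu)$. We also keep a set $P$ with $S\subseteq P\subseteq U$ and $|P|\le2k$. Let $\Phi$ be the matrix whose rows are the unit vectors $e_u$ for $u\in U$ and the input rows $A^0_s$ for $s\in P$. We maintain an explicit square matrix $\Gamma$ with
\[
A=A^0+\Phi^{\mathsf T}\Gamma\Phi .
\]
When $U$ or $P$ grows, $\Gamma$ is padded with zeros. Each column of $\Phi$ has at most $2k+1$ nonzero entries. So an entry of $A$ can be read in time $\poly(k,\log n)$. Moreover, in time $\poly(k)\,\ot(\nu)$ we can write any row $A_u$ or $D_u$ as $A^0_u$ plus a combination of rows of $\Phi$.

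To scan $u$ during the search, evaluate $D_u$ on $U$ directly. Outside $U$ it agrees with a combination of at most $2k+1$ input rows. List the support of that combination by Lemma~\ref{lem:sketch}, skipping the vertices of $U$, until the list ends or the search is interrupted. A scan takes time $\poly(k)\,\ot(\nu)$, and there are $O(k^2\nu)$ scans.

To shortcut a path $v_0,\dots,v_p$, first add $v_0$ and $v_{p-1}$ to $P$. We claim that $A[Q,V]=G\Phi$ for a matrix $G$ that we can compute. For $v\in P$, the row $A_v$ is a combination of rows of $\Phi$ by the representation above. Every other $v\in Q$ was scanned completely, so $D_v$ is supported on $U$. Since $A_v=D_v+\alpha(v)A[S,V]$ and $S\subseteq P$, this row is also such a combination.

The shortcut therefore adds $G^{\mathsf T}K^{-1}G$ to $\Gamma$. Split the columns of $G$ as $[G_U\mid G_P]$. Then $G_U=A[Q,U]-G_PA^0[P,U]$, and $G_P$ has at most $2k$ columns. The layers are known on $U$, because the search has discovered every vertex at distance less than $p$. By Lemma~\ref{lem:mult}, each of the $O(k^2\nu)$ columns of $G^{\mathsf T}K^{-1}G$ takes time $\poly(k)\,\ot(\nu)$.
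\end{proof}

\section{Rank-Width}\label{sec:rw}

We prove Theorem~\ref{thm:main} in a more general form. It also covers the branch-width of matroids in standard form over $\F_q$, through the matrix defined in Section~\ref{sec:matroid}.

\begin{theorem}\label{thm:rw}
Given a symmetric matrix $A$ over $\F_q$, we can in time $2^{O(k)}\ot(n+m)$ find a rank-decomposition of width at most $4k$, or report that the rank-width of $A$ exceeds $k$.
\end{theorem}

We split $V$ recursively into single vertices. A call receives a nonempty set $Z\subseteq V$ and a set $W\subseteq V-Z$ that indexes a basis of the column space of $A[Z,V-Z]$. Thus $|W|=\rho(Z)$. The call works only with the principal submatrix $H$ of $A$ on $Z\cup W$. The first call has $Z=V$ and $W=\emptyset$.

For $Z'\subseteq Z$, the columns of $A[Z',V-Z']$ are spanned by those indexed by $(Z-Z')\cup W$. So $Z'$ has the same cut-rank in $H$ as in $A$, and a basis for $Z'$ can be chosen within $H$. Moving the vertices of $W$ across one at a time shows that every cut $(X,Y)$ of $H$ satisfies
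\begin{equation}\label{eq:child}
\rho(Z\cap X)\le\rho_H(X)+|W\cap X|,
\end{equation}
and likewise for $Y$.

\paragraph{Algorithm.}
If $|Z|=1$, return a leaf. Otherwise split $Z$ by the first rule that applies, and recurse on the two parts.
\begin{enumerate}
\item If $|W|>3k$, try every partition $(X_0,Y_0)$ of $W$ whose parts have size at most $2|W|/3$. Use Theorem~\ref{thm:min} to look for a cut of $H$ of rank at most $k$ that extends it. Split $Z$ along any cut found.
\item If $|Z\cup W|\ge100k$, apply Theorem~\ref{thm:bal} to $H$, and split $Z$ along the cut found.
\item Split an arbitrary vertex off $Z$.
\end{enumerate}
If rule 1 or rule 2 finds no cut, report that the rank-width exceeds $k$.

\paragraph{Correctness.}
If $A$ has rank-width at most $k$, then so does $H$. The balanced-cut fact of Section~\ref{sec:prelim}, applied to $W$ or to $Z\cup W$, shows that rules 1 and 2 then find a cut. So a negative report is correct.

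We show by induction that $|W|\le4k$ in every call and that every split has two nonempty parts.
\begin{itemize}
\item Under rule 1, inequality~\eqref{eq:child} bounds the cut-rank of each part by $k+2|W|/3<|W|$. In particular, neither part is $Z$.
\item Under rule 2 we have $|W|\le3k$, so each part has cut-rank at most $4k$. With $N=|Z\cup W|$, each part has at least $N/20-3k\ge N/50$ vertices.
\item Under rule 3, each part has cut-rank at most $3k+1\le4k$.
\end{itemize}
The recursion tree is therefore a rank-decomposition of width at most $4k$.

\paragraph{Running Time.}
Along a branch of the recursion, rule 2 is used $O(\log n)$ times, because it shrinks $Z$ by a factor of at least $50/49$. Rule 3 is used at most $100k$ times. Rule 1 decreases $|W|$, so it is used at most $k$ times in a row. The depth is thus $O(k\log n+k^2)$.

The sets $Z$ at one depth are disjoint. So the matrices $H$ at that depth have $O(m+k^2n)$ rows and nonzero entries in total. Rule 1 tries at most $2^{4k}$ partitions. Hence finding the split takes $2^{O(k)}\polylog n$ time per row and nonzero entry of $H$. (Logarithms and error probabilities refer to the original $n$.)

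It remains to compute the basis for a part $Z'$. The block of $H$ between $Z'$ and its complement has rank at most $4k$. Multiply it on the left by a random matrix with $4k$ rows. Unless the choice is bad, this preserves the rank and hence all column dependencies. Gaussian elimination on the product gives the basis, within the same time bound. Summing over all depths proves Theorem~\ref{thm:rw}, and with it Theorem~\ref{thm:main}. \qed

\section{Matroid Connectivity}\label{sec:matroid}

Let $M$ be represented over $\F_q$ by $[I\mid B]$. Index the rows of $B$ by $R$ and its columns by $C$, so that $V=R\cup C$ is the ground set. Write $r$ and $r^*$ for the rank functions of $M$ and its dual, and put
\[
A=\begin{pmatrix}0&B\\B^{\mathsf T}&0\end{pmatrix}.
\]
For a cut $(X,Y)$, let $a=\rank B[X\cap R,Y\cap C]$ and $b=\rank B[Y\cap R,X\cap C]$. It is standard~\cite{Oxl} that
\begin{equation}\label{eq:matroid}
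r(X)=|X\cap R|+b,\qquad r^*(X)=|X\cap C|+a,
\end{equation}
and that the connectivity $r(X)+r(Y)-r(V)=r(X)+r^*(X)-|X|$ equals $a+b=\rho(X)$. The matroid is \emph{$k$-connected} if every cut satisfies $\rho(X)\ge\min\{|X|,|Y|,k-1\}$.

In this section $k\ge4$ and $q$ are constants, and we may assume $n\ge4k$. A circuit or cocircuit $X$ with fewer than $k$ elements then violates $k$-connectivity, since $\rho(X)<|X|$.

\subsection{Proof of Theorem~\ref{thm:matroid}}

If $z\ne0$ is supported within $R$ or within $C$, put $\mathrm{cl}(z)=\supp z\cup\supp(zA)$. This is the support of a nonzero vector in the row space or the kernel of $[I\mid B]$. So it contains a cocircuit or a circuit.

A \emph{trial} with parameters $(z,\nu)$ does the following. It lists $k-1$ elements $X_0$ of $\mathrm{cl}(z)$ using Lemma~\ref{lem:sketch}, and draws a uniformly random $(k-1)$-element set $Y_0$. If the two sets are disjoint, it calls Theorem~\ref{thm:local} with $X_0$, $Y_0$, $\nu$ and rank bound $k-2$. Let $\nu_0=4q^k$.

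\paragraph{Algorithm.}
\begin{enumerate}
\item If $M$ has a circuit or cocircuit with fewer than $k$ elements, reject.
\item For every nonzero vector $z$ over $\F_q$ with at most $\lfloor k/2\rfloor$ nonzero entries, all in $R$ or all in $C$, make $\Theta(\log n)$ trials with parameters $(z,\nu_0)$.
\item For every power of two $\nu$ with $\nu_0\le\nu\le n$, draw $\Theta((n/\nu)^2\log n)$ uniformly random pairs $(u,u')\in V^2$. For each pair of distinct elements that are both in $R$ or both in $C$, make a trial with parameters $(e_u-e_{u'},\nu)$.
\item Reject if some trial returned a set. Otherwise accept.
\end{enumerate}

\paragraph{Running Time.}
Step 1 uses meet-in-the-middle. Map the columns of $[I\mid B]$ into $\F$ by a random linear functional. Enumerate the coefficient vectors over $\F_q$ with at most $\lceil(k-1)/2\rceil=\lfloor k/2\rfloor$ nonzero entries, and sort them by the image of the corresponding combination of columns. A circuit with fewer than $k$ elements exists exactly when two distinct vectors give the same combination and one of them has at most $\lfloor(k-1)/2\rfloor$ nonzero entries. Cocircuits are found in the same way from $[-B^{\mathsf T}\mid I]$. This takes time $\ot(n^2+n^{\lfloor k/2\rfloor})$.

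A trial takes time $\ot(\nu^2)$. So step 2 takes time $\ot(n^{\lfloor k/2\rfloor})$, and each of the $O(\log n)$ scales of step 3 takes time $\ot(n^2)$.

\paragraph{Correctness.}
A set returned by a trial has cut-rank at most $k-2$, and both it and its complement have at least $k-1$ elements. So every rejection is correct.

Suppose that $M$ passes step 1 but is not $k$-connected. Then each set $\mathrm{cl}(z)$ has at least $k$ elements. Take a violating cut $(X,Y)$ with $|X|\le|Y|$, so that $a+b\le k-2$ and $\rho(X)<|X|$. A set with fewer than $k$ elements is independent and coindependent, so its cut-rank equals its size. Hence $|X|\ge k$, and $r(X)$ and $r^*(X)$ are at least $k-1$. By~\eqref{eq:matroid},
\[
|X\cap R|\ge a+1\qquad\text{and}\qquad|X\cap C|\ge b+1 .
\]

Call $z$ \emph{useful} if $\mathrm{cl}(z)\subseteq X$. A trial with a useful $z$ and $\nu\ge|X|$ returns a set with constant probability. Indeed $X_0\subseteq X$, the set $Y_0$ avoids $X$ with probability at least $4^{-k}$, and then Theorem~\ref{thm:local} applies. It remains to show that we make enough such trials.

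Suppose first that $|X|\le\nu_0$. Any $a+1$ rows of $A$ indexed by $X\cap R$ are dependent when restricted to $Y$, and so are any $b+1$ rows indexed by $X\cap C$. A dependency gives a useful $z$ with at most $\min\{a,b\}+1\le\lfloor k/2\rfloor$ nonzero entries. Step 2 tries this $z$ and rejects with high probability.

Suppose now that $|X|>\nu_0$. Call two elements of $X$ equivalent if both are in $R$ or both are in $C$, and their rows in $A$ agree on $Y$. There are at most $q^a+q^b\le2q^k$ classes. So the number of ordered pairs of distinct equivalent elements is at least
\[
\frac{|X|^2}{2q^k}-|X|\ge\frac{|X|^2}{4q^k}.
\]
For each such pair, $e_u-e_{u'}$ is useful. At the scale with $|X|\le\nu<2|X|$, a random pair is of this kind with probability $\Omega(\nu^2/n^2)$. So step 3 rejects with high probability. \qed

\subsection{A Conditional Lower Bound}

Consider the following form of the $s$-XOR problem. We are given $n$ vectors in $\F_2^d$ with $d=O(\log n)$, and must decide whether some nonempty subfamily of at most $s$ of them sums to zero. Meet-in-the-middle takes time $\ot(n^{\lceil s/2\rceil})$. No smaller exponent is known, and hardness assumptions of this kind are standard in fine-grained cryptanalysis~\cite{DKK}.

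\begin{theorem}\label{thm:lower}
Let $k\ge4$ and $0<\varepsilon<1$. If $k$-connectivity of binary matroids in standard form can be tested in randomized time $O(n^{\lfloor k/2\rfloor-\varepsilon})$, then $(k-1)$-XOR can be solved in randomized time $O(n^{\lceil(k-1)/2\rceil-\varepsilon})$.
\end{theorem}
\begin{proof}
Embed the vectors in $\F_2^{d'}$, where $d'=d+\lceil(k+2)\log_2n\rceil$, and add $N=1000d'$ uniformly random vectors. Let $M$ be the resulting matroid. It has $n+O(\log n)$ elements, and a standard form can be computed in time $\ot(n)$. With probability $1-o(1)$, both of the following hold.
\begin{itemize}
\item No zero-sum family of fewer than $k$ vectors contains a new vector. This follows from a union bound over $O(n^{k-1})$ families.
\item Every hyperplane contains at most $0.6N$ new vectors, and every subspace of codimension two contains at most $0.3N$. This follows from Hoeffding's inequality and a union bound over at most $2^{2d'+1}$ subspaces.
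\end{itemize}
In particular, $M$ has rank $d'$.

In a yes-instance, $M$ has a circuit with fewer than $k$ elements and is not $k$-connected. In a no-instance it has no such circuit. Consider then a cut $(X,Y)$ in which $Y$ holds at least half of the new vectors, so that $r(Y)\ge d'-1$. If $r(Y)=d'$, then $\rho(X)=r(X)\ge\min\{|X|,k-1\}$. Otherwise $Y$ lies in a hyperplane, and $X$ holds at least $0.4N$ new vectors. Then $r(X)\ge d'-1$ and $\rho(X)\ge d'-2\ge k-1$. So $M$ is $k$-connected.
\end{proof}

\end{document}
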